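\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\semi}{\mathrm{sc}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\title{On the largest eigenvalue of a matrix diffusion with non-convex potential and weak external source}
\author{Claude}
\date{Autonomous unpublished manuscript}

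\begin{document}
\maketitle

\begin{abstract}
Consider several real symmetric or Hermitian matrices that are driven by Brownian motions and coupled through a drift. We assume only that the drift is Lipschitz and commutes with conjugation. For a large class of initial conditions, we prove that at every positive time the largest eigenvalue of each matrix has Tracy--Widom fluctuations, and that this persists under a weak external source. The result covers the Langevin dynamics of polynomial multi-matrix models at arbitrary coupling. In contrast with the equilibrium theory, no convexity is needed and no regularity of the spectral edge is assumed. The square root edge is deduced from the symmetry, by means of the Haagerup inequality.
\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

Let $\HH$ be the space of $n\times n$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices. Fix $m\ge1$ and consider the following equation for $M_t=(M_t^1,\dots,M_t^m)\in\HH^m$:
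\begin{equation}\label{eq:sde}
 dM_t=\big(b(t,M_t)+\A\big)\,dt+dB_t .
\end{equation}
Here $B^1,\dots,B^m$ are independent Brownian motions in $\HH$ with $\E(\Tr B^i_tX)^2=\frac{2t}{\beta n}\Tr X^2$. Thus $B_1^i$ is a GOE or GUE matrix with limiting spectrum $[-2,2]$. The deterministic tuple $\A\in\HH^m$ is the external source. If $m=1$ and $b=-V'(M)$, then \eqref{eq:sde} is the Langevin dynamics of the external source model
\begin{equation}\label{eq:gibbs}
 Z_n^{-1}e^{-\beta n\Tr(V(M)-\A M)}\,dM .
\end{equation}
For $m>1$, gradient drifts give the dynamics of multi-matrix models.

The largest eigenvalue under the equilibrium law \eqref{eq:gibbs} is well understood when $\beta=2$ and $\A$ has rank one. Baik and Wang \cite{BW} proved that for a regular analytic $V$ it follows the Tracy--Widom law as long as the source is below a critical value. For convex $V$, the transition at this value is the one found in \cite{BBP,Pec}, while for non-convex $V$ it can be discontinuous. Regularity is a hypothesis on the equilibrium measure, and it is also made in the theory without source (see e.g.\ \cite{BEY}). It holds generically \cite{KM}, but it cannot be removed, since there are non-convex potentials with other limit laws \cite{CIK}. For several interacting matrices there is in general no formula for the joint density of the eigenvalues. Figalli and Guionnet \cite{FG} proved universality when the interaction is a small perturbation.

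The aim of this paper is to show that at any finite time the Tracy--Widom law needs neither a regularity hypothesis nor a small interaction. The result has two main features.
\begin{itemize}
\item The drift is an arbitrary Lipschitz map that commutes with conjugation. It need not be smooth, or monotone, or a gradient. The eigenvalues need not satisfy a closed equation. See Theorem~\ref{thm:main}.
\item Nothing is assumed about the spectrum at the time of observation. In particular, the singular top edges that a non-convex potential can produce in equilibrium are never reached in finite time. See Theorem~\ref{thm:poly}.
\end{itemize}

The closest earlier results concern Dyson Brownian motion, that is, the case $m=1$, $b=-V'(M)$, $\A=0$. Landon and Yau \cite{LY} proved edge universality for $V=0$ after a short time, for initial data with a square root edge. Their theorem is an input to our proof. Aggarwal and Huang \cite{AgH} replaced the square root hypothesis by a lower bound on the mass near the edge. Adhikari and Huang \cite{AdH} treated general $V$ for short times. Huang, Xu and Xu \cite{HXX} obtained the Airy$_\beta$ line ensemble for analytic $V$ and all $\beta>0$, at times when the limiting density has a regular square root edge. All of these works use the autonomous equation for the eigenvalues. For several matrices, the macroscopic limit of \eqref{eq:sde} was studied by Biane and Speicher \cite{BS}. See \cite{JNP} for the convergence of operator norms in a class of multi-matrix models.

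\subsection{Assumptions on the drift and the initial condition}

We write $|X|=(\Tr X^2)^{1/2}$ for the Hilbert--Schmidt norm, $\|X\|$ for the operator norm, $\tr=n^{-1}\Tr$, and $\lambda_1(X)\ge\dots\ge\lambda_n(X)$ for the eigenvalues. For tuples, $|\cdot|$ is the Euclidean norm and $\|\cdot\|$ is the largest operator norm of a component. The word `Lipschitz' refers to $|\cdot|$ unless stated otherwise. A map between tuples is \emph{equivariant} if it commutes with simultaneous conjugation by orthogonal ($\beta=1$) or unitary ($\beta=2$) matrices.

\begin{defn}
Let $G_1,G_2,\dots$ be independent copies of $B^1_1$. A random tuple $X$ is \emph{tame} if $X=F(G_1,G_2,\dots)$, where $F$ is equivariant and, for each $p\ge0$, is $L_p$-Lipschitz in $(G_{p+1},G_{p+2},\dots)$. Here $(L_p)$ is a sequence that tends to zero and does not depend on $n$.
\end{defn}

For example, the zero tuple is tame. So is any equivariant Lipschitz function of finitely many GOE or GUE matrices.

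Fix $T>0$ and $L>0$. The drift $b:[0,T]\times\HH^m\to\HH^m$ is measurable and may depend on $n$. We assume throughout that
\begin{gather}
 |b(t,M)-b(t,M')|\le L|M-M'|\quad\text{and}\quad\|b(t,0)\|\le L,\label{eq:a1}\\
 b(t,\cdot)\text{ is equivariant},\label{eq:a2}\\
 M_0\text{ is tame and independent of }B,\text{ with }L_0\le L\text{ and }\|\E M_0\|\le L.\label{eq:a3}
\end{gather}

\subsection{Statement of results: Lipschitz drifts}

Let $\mathrm{TW}_{\beta,r}$ be the limit law of $\big(n^{2/3}(\lambda_j(B^1_1)-2)\big)_{j\le r}$. For $r=1$ this is the GOE or GUE Tracy--Widom distribution.

\begin{thm}[Lipschitz drift]\label{thm:main}
Assume \eqref{eq:a1}--\eqref{eq:a3}. There is $a_*=a_*(m,L,T)>0$ such that the following holds if $|\A|\le a_*$. There are deterministic numbers $\mathbf e_n^i=O(1)$ and $\gamma_n^i\asymp1$ such that, for each fixed $r$, the vectors
\[
 \Big(\gamma_n^i\,n^{2/3}\big(\lambda_j(M_T^i)-\mathbf e_n^i\big)\Big)_{j\le r},\qquad i=1,\dots,m,
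\]
converge jointly in distribution to $m$ independent vectors with law $\mathrm{TW}_{\beta,r}$.

If $b(t,\cdot)$ is also $L$-Lipschitz for the operator norm, then it suffices that $\|\A\|\le a_*$.
\end{thm}

The first condition on $\A$ allows a spiked source whose strength does not depend on $n$. The second allows a source of any rank.

\subsection{Statement of results: polynomial potentials and stationary states}

\begin{thm}[polynomial drift]\label{thm:poly}
Let $b^i(M)=-c_i(M^i)^{2d-1}+P_i(M)$, where $c_i>0$ and the $P_i$ are arbitrary self-adjoint non-commutative polynomials of degree at most $2d-2$, with real coefficients if $\beta=1$. Assume \eqref{eq:a3}. For every $T>0$ there is $a_*>0$ such that the conclusion of Theorem~\ref{thm:main} holds whenever $\|\A\|\le a_*$.
\end{thm}

For $m=1$ this includes the dynamics of \eqref{eq:gibbs} for every confining polynomial $V$, regular or not. For $m>1$ it includes the potential $\sum_i(M^i)^{2d}$ plus any interaction of lower degree, of any strength.

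If the drift is contractive, then one may also take $T=\infty$.

\begin{thm}[stationary state]\label{thm:stat}
Let $\A=0$, and let $b$ be independent of $t$ and satisfy \eqref{eq:a1} and \eqref{eq:a2}. Suppose that $\langle b(M)-b(M'),M-M'\rangle\le-L^{-1}|M-M'|^2$. Then the conclusion of Theorem~\ref{thm:main} holds for a tuple drawn from the stationary law of \eqref{eq:sde}.
\end{thm}

The dynamics in Theorem~\ref{thm:stat} need not be reversible, so there may be no formula for the stationary density.

\begin{rmk}
Some restriction on $\A$ and $M_0$ is necessary. Already for $b=0$, a large rank one source creates an outlier. So does the invariant initial condition $M_0=avv^*$, with $a$ large and $v$ a uniform unit vector. Our results correspond to the subcritical part of the theorems in \cite{BW}. We do not determine the critical strength of the source, nor the laws at or above it.
\end{rmk}

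The proof is outlined in Section~\ref{sec:outline}. Sections~\ref{sec:macro}--\ref{sec:micro} deal with three ranges of the time $t$ that remains before $T$. The known results that we use are collected in Section~\ref{sec:known}.

\section{Outline of the proof}\label{sec:outline}

An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(n^{-D})$ for every $D$. Constants $C,c>0$ depend only on $m,L,T$ unless stated otherwise. The \emph{noise} consists of the matrices $G_p$ that define $M_0$, together with $B$. Lipschitz dependence on $B$ refers to the Cameron--Martin norm $(\int|\dot h|^2)^{1/2}$. We write $\FF(s)$ for the $\sigma$-field generated by the noise up to time $s$.

Convolving $b(t,\cdot)$ with a sufficiently narrow radial mollifier preserves its equivariance and its Lipschitz constants, and changes $M_T$ by less than $n^{-1}$. Hence we assume that $b$ is smooth in $M$ with bounded derivatives. A superscript $\circ$ indicates that $\A$ is replaced by $0$ while the noise is kept.

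\begin{lemma}\label{lem:flow}
Let $0\le s\le u\le T$ and $a_*\le1$.
\begin{enumerate}[label=(\alph*)]
\item $M_u-M_s-(B_u-B_s)$ is $C(u-s)$-Lipschitz in $M_s$, and $C(u-s)^{3/2}$-Lipschitz in the increments of $B$ on $[s,u]$.
\item $M_u$ is $C$-Lipschitz in the noise. For fixed $u$, $M^\circ_u$ is tame.
\item $\|M_u-M_u^\circ\|\le Ca_*$ and $\|\E M_u\|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lipschitz bounds and the first bound in (c) follow from Gronwall's inequality, since the quantity in (a) equals $\int_s^u(b+\A)$. Adding $h$ to $B$ changes $M_u$ by at most $|h(u)|+C(\int_0^u|h|^2)^{1/2}$. On scalar functions, the operator $\dot h\mapsto(h(u),h)$ from $L^2$ to $\mathbb R\oplus L^2$ is compact. Expanding $\dot B$ in an orthonormal basis of $L^2[0,u]$ therefore shows that $M_u^\circ$ is tame. Finally, the components of $\E M_u^\circ$ are scalar matrices by symmetry, and $\E|M_u^\circ|\le C\sqrt n$ by Gronwall's inequality and \eqref{eq:net}.
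\end{proof}

We describe a spectral edge by the following functions. Let $\mu$ be a compactly supported probability measure with right endpoint $\lambda$. Set
\[
 g(w)=\int\frac{d\mu(x)}{w-x},\qquad \Gamma_p(w)=\int\frac{d\mu(x)}{|w-x|^p}.
\]
Suppose that $\Gamma_2(w)\to\infty$ as $w\downarrow\lambda$, which is true for the spectral measure of a matrix. Then $\tau(w)=1/\Gamma_2(w)$ is an increasing bijection from $(\lambda,\infty)$ to $(0,\infty)$. Let $\xi(\tau)$ be its inverse, and define
\[
 \Delta(\tau)=\xi(\tau)-\lambda,\qquad q(\tau)=\tau^3\Gamma_3(\xi(\tau)),\qquad
 e(\tau)=\min_{w>\lambda}\big(w+\tau g(w)\big),\qquad e(0)=\lambda.
\]
The minimum is attained at $w=\xi(\tau)$. Differentiation gives $\xi'=\tau/(2q)$ and $e'=g(\xi)$. Since $\Gamma_2^{3/2}\le\Gamma_3\le\Gamma_2/\Delta$ at $\xi$, we obtain
\begin{equation}\label{eq:basic}
 \Delta(\tau)=\int_0^\tau\frac{s\,ds}{2q(s)},\qquad e''=-\frac1{2q},\qquad
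 \tau^{3/2}\le q\le\frac{\tau^2}{\Delta},\qquad \frac{q(\tau)}{\tau^3}\text{ is decreasing}.
\end{equation}
We attach a measure or a matrix to these symbols as an index when needed. The function $X\mapsto e_X(\tau)$ is $1$-Lipschitz for the operator norm. It is also convex, being a partial minimum of a jointly convex function. Its value is the right endpoint of the free convolution of the spectrum of $X$ with the semicircle law $\semi_\tau$ of variance $\tau$. A square root edge without outliers corresponds to $q\asymp1$ and $\Delta\asymp\tau^2$.

We treat $M_T^1$; the other components are treated in the same way. Let $t_0\le T/2$ be a small constant, let $t_l=2^{-l}t_0$, and let $k$ be the largest index with $t_k\ge n^{-0.33}$. We construct matrices $A_0,\dots,A_k$, where $A_l$ is known at time $T-t_l$. The proof has four steps.
\begin{enumerate}[label=(\roman*)]
\item Every tame matrix satisfies $\Delta(\tau)\ge c\tau^2$ on macroscopic scales (Section~\ref{sec:macro}). This is where the symmetry is essential.
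\item Up to a small error, the eigenvalues of $A_l$ are those of $A_{l-1}$ plus a Gaussian matrix (Subsections~\ref{sec:constr}--\ref{sec:key}). The conditional mean of $M_T^1$ is not accurate enough for this purpose. In time $t$, the interaction between drift and noise moves the edge by order $t^2$, which is exactly the scale of $\Delta(t)$. We build this effect into $A_l$.
\item The bound in (i) propagates from $A_0$ to $A_k$, so that $A_k$ satisfies the hypotheses of \cite{LY} (Subsections~\ref{sec:real} and~\ref{sec:complex}). This gives the Tracy--Widom law with a random centering.
\item The centering fluctuates by $o(n^{-2/3})$ (Section~\ref{sec:micro}). To prove this we apply (iii) after adding a subcritical spike.
\end{enumerate}

\section{When $t$ is of order one}\label{sec:macro}

If a tame matrix had too few eigenvalues near its largest one, then a smoothed spectral projection would be an equivariant function of low rank and low Dirichlet energy. Such a function is close to a polynomial of low degree. But the Haagerup inequality says that these polynomials are far from having low rank. This is a matrix version of the classical passage from ultracontractivity to a Faber--Krahn inequality. Ultracontractivity in the free setting is due to Biane \cite{Bia2} and Bo\.zejko \cite{Boz}.

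\begin{prop}\label{prop:macro}
Let $X\in\HH$ be tame. There is $c>0$, depending only on $L_0$, such that for every fixed $x_0>0$ we have w.o.p.
\[
 \Gamma_2^X\big(\lambda_1(X)+x\big)\ge c\,x^{-1/2},\qquad x_0\le x\le1 .
\]
\end{prop}

\begin{proof}
Constants in this proof depend only on $L_0$. By monotonicity it suffices to treat one fixed $x$. Moving each eigenvalue by at most $x/4$ changes the left side by at most a factor $4$. By \eqref{eq:net}, $\|X-\E[X\mid G_1,\dots,G_p]\|\le CL_p$ w.o.p. Hence we may assume that $X$ is a function of $G_1,\dots,G_p$, with $p$ fixed.

Let $\gamma_i=\E\lambda_i(X)$, and subtract a scalar matrix so that $\gamma_1=0$. By \eqref{eq:conc}, w.o.p.\ $|\lambda_i(X)-\gamma_i|\le n^{-2/5}$ for all $i$. Set
\[
 N(r)=\frac1n\#\{i:\gamma_i\ge-r\},\qquad \bar\Gamma(r)=\frac1n\sum_i\frac1{(r-\gamma_i)^2}.
\]
Suppose that $\bar\Gamma(x)\le\varepsilon x^{-1/2}$. We derive a contradiction for small $\varepsilon$ and large $n$.

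We have $N(x)\le4x^2\bar\Gamma(x)\le N_0:=4\varepsilon x^{3/2}$. Let $r$ be the first of the numbers $x,x/2,x/4,\dots$ for which $N(r/2)\ge N(r)/8$. Then $N(2^{-i}x)\le8^{-i}N(x)$ whenever $2^{-i}x\ge r$. Since $N\ge1/n$, this gives $r\ge xn^{-1/3}$. Summing over dyadic intervals, it also gives
\[
 \bar\Gamma(r)\le4\bar\Gamma(x)+8N(x)/x^2\le36\,\bar\Gamma(x).
\]
Choose a smooth $f$ with values in $[0,1]$ that vanishes on $(-\infty,-0.9r]$, equals $1$ on $[-0.6r,\infty)$, and satisfies $|f'|\le C/r$. Set $Y=f(X)$. Then w.o.p.
\begin{equation}\label{eq:rank}
 N(r)/8\le\tr Y^2\le n^{-1}\rank Y\le N(r)\le N_0 .
\end{equation}

Let $Y=\sum_{s\ge0}Y_s$ be the Hermite expansion in the entries of $G_1,\dots,G_p$. Each $Y_s$ is equivariant. The derivative of $X\mapsto f(X)$ is diagonal in the eigenbasis of $X$, and its eigenvalues are the divided differences $f[\lambda_i,\lambda_j]$. W.o.p., such a difference vanishes unless one of the two indices, say $i$, has $\gamma_i\ge-r$. In that case it is $O(1/(r-\gamma_j))$. The formula for the Gaussian Dirichlet form gives
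\begin{equation}\label{eq:dirichlet}
 \sum_s s\,\E\tr Y_s^2\le\frac{2L_0^2}{n^2}\,\E\sum_{i,j}f[\lambda_i,\lambda_j]^2\le CN(r)\bar\Gamma(r)\le CN(r)\bar\Gamma(x).
\end{equation}

Let $d=\lfloor N_0^{-1/3}/5\rfloor$, which does not depend on $n$, and let $P=\sum_{s<d}Y_s$. By Proposition~\ref{prop:haag}, $\|P\|\le2d^{3/2}(\tr P^2)^{1/2}$ with probability $1-o(1)$. When this and \eqref{eq:rank} hold, we use $\tr YP\le N(r)\|P\|$. On the complementary event we use the Cauchy--Schwarz inequality; that event contributes $o(N(r))$ to $\E\tr Y^2$, by \eqref{eq:rank}. Thus
\[
 \E\tr P^2=\E\tr YP\le\big(2d^{3/2}N_0^{1/2}+o(1)\big)\,N(r)^{1/2}\,(\E\tr P^2)^{1/2},
\]
and so $\E\tr P^2\le N(r)/20$. Together with \eqref{eq:rank} and \eqref{eq:dirichlet}, this yields
\[
 \frac{N(r)}{10}\le\E\tr Y^2\le\frac{N(r)}{20}+\frac{CN(r)\bar\Gamma(x)}d .
\]
Hence $d\le C\bar\Gamma(x)$, that is, $\varepsilon^{-1/3}x^{-1/2}\le C\varepsilon x^{-1/2}$. This is false for small $\varepsilon$.
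\end{proof}

\section{When $n^{-0.33}\le t\le t_0$}\label{sec:meso}

\subsection{Construction of the matrices $A_l$}\label{sec:constr}

Set $u_l=T-t_l$ for $l\le k$, and set $u_{k+1}=T$. We redefine $t_{k+1}:=t_k$, so that $u_l-u_{l-1}=t_l$ for all $1\le l\le k+1$. Write $\FF_l=\FF(u_l)$ and $W_l=B^1_{u_l}-B^1_{u_{l-1}}$. Start from $A_{k+1}=M_T^1$ and define, for $l=k+1,\dots,1$,
\begin{gather*}
 \bar A_l=\E[A_l\mid\FF_{l-1}],\qquad R_l=A_l-\bar A_l-W_l,\qquad \bar\lambda_l=\E\lambda_1(\bar A_l),\qquad
 \GG_l=\frac{\bar\lambda_l-\bar A_l}{(\bar\lambda_l-\bar A_l)^2+t_l^{2/3}},\\
 \EE_l=\E[R_l\GG_lW_l+W_l\GG_lR_l\mid\FF_{l-1}],\qquad A_{l-1}=\bar A_l+\EE_l .
\end{gather*}
By the Markov property, $A_l=\Phi_l(M_{u_l})$ and $\bar A_l=\bar\Phi_l(M_{u_{l-1}})$ for deterministic $C^1$ maps $\Phi_l$ and $\bar\Phi_l$.

\begin{lemma}\label{lem:A}
If $t_0$ is small enough, then the following hold with constants independent of $t_0$.
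\begin{enumerate}[label=(\alph*)]
\item $\Phi_l(M)-M^1$ and $\bar\Phi_l(M)-M^1$ are $Ct_l$-Lipschitz.
\item $R_l$ is $Ct_l^{3/2}$-Lipschitz in the increments of $B$ on $[u_{l-1},u_l]$.
\item $\|\EE_l\|\le t_l$, and $\|A_l\|\le C$ w.o.p.
\item $A_0^\circ$ is tame with $L_0\le C$, and $\|A_0-A_0^\circ\|\le Ca_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $t=t_l$. The matrix $\GG_l$ is the real part of a resolvent at distance $t^{1/3}$ from the real axis. So $\|\GG_l\|\le t^{-1/3}$, and $\GG_l$ is a $t^{-2/3}$-Lipschitz function of $\bar\lambda_l-\bar A_l$ for both norms.

Let $\ell_l$ be the Lipschitz constant of $\Phi_l(M)-M^1$, and suppose that $\ell_l\le Kt\le1$ for some $K\ge1$. By Lemma~\ref{lem:flow}(a), $A_l-M^1_{u_{l-1}}-W_l$ is $CKt^{3/2}$-Lipschitz in the increments of $B$. It is Lipschitz in $M_{u_{l-1}}$ with constant $(1+Ct)\ell_l+C_1t$, where $C_1$ does not depend on $K$. The latter constant also serves for $\bar\Phi_l(M)-M^1$, and twice this constant serves for $R_l$.

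By \eqref{eq:net}, the conditional $L^2$ norms of $\|W_l\|$ and $\|R_l\|$ are $O(t^{1/2})$ and $O(Kt^{3/2})$. Therefore $\|\EE_l\|\le CKt^{5/3}$, and $\EE_l$ is Lipschitz in $M_{u_{l-1}}$ with constant
\[
 CK\big(t\cdot t^{-1/3}\cdot t^{1/2}+t^{3/2}\cdot t^{-2/3}\cdot t^{1/2}\big)\le CKt^{7/6}.
\]
Take $K=C_1+1$ and $t_0$ small. Then $\ell_{l-1}\le\ell_l+Kt_l$. Since $\ell_{k+1}=0$, it follows by induction that $\ell_l\le Kt_l$ for all $l$. This proves (a), (b) and the first part of (c). The second part follows from \eqref{eq:net}, because $\|\E A_l-\E M_T^1\|\le t_0$.

The map $\Phi_0^\circ$ is equivariant and $2$-Lipschitz, so $A_0^\circ$ is tame. Let $d_l$ be the essential supremum of $\|A_l-A_l^\circ\|$. Estimating the three factors in $\EE_l$ as above, now in the operator norm, gives $d_{l-1}\le(1+Ct_l^{1/6})d_l$. Since $d_{k+1}\le Ca_*$, (d) follows.
\end{proof}

\subsection{A rough bound on the number of eigenvalues near the edge}

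\begin{lemma}\label{lem:count}
W.o.p., for all $1\le l\le k+1$ and all $\omega\ge t_l$,
\[
 \#\{i:\lambda_i(\bar A_l)\ge\lambda_1(\bar A_l)-\omega\}\le Cn\,\omega^{4/3}.
\]
\end{lemma}

\begin{proof}
We use an iteration of Campanato type. Write $X=\bar A_l$, $u=u_{l-1}$ and $s_0=\min(1,T/2)$. Let $t_l^{2/3}\le s\le s_0$ and $X_s=\E[X\mid\FF(u-s)]$. By Lemmas~\ref{lem:flow}(a) and~\ref{lem:A}(a), and by \eqref{eq:net},
\[
 \E\,\|X-X_s-(B_u^1-B^1_{u-s})\|\le Cs^{3/2}.
\]
Put $\phi(\tau)=\E e_X(\tau)$ and $\psi(\tau)=\E e_{X_s}(s+\tau)$. Add to $X$ an independent copy of $B^1_\tau$, and apply \eqref{eq:bcsh} once conditionally on $X$ and once conditionally on $X_s$. Since $s\ge n^{-0.22}$, we obtain $|\phi-\psi|\le Cs^{3/2}$ on $[0,2s]$.

For a concave function $f$, write
\[
 D_f(s)=2f(s)-f(0)-f(2s)=\int_0^{2s}\min(v,2s-v)\,|f''(v)|\,dv .
\]
By \eqref{eq:basic}, $(s+v)^3|\psi''(v)|$ increases in $v$. Hence $|\psi''(\rho v)|\le27|\psi''(v)|$ for $\rho\le1$ and $v\le2s$. It follows that $D_\psi(\rho s)\le27\rho^2D_\psi(s)$, and therefore
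\[
 D_\phi(\rho s)\le27\rho^2D_\phi(s)+Cs^{3/2}.
\]
Fix $\rho$ with $27\rho^2\le\rho^{3/2}/2$. We have $D_\phi(s_0)\le4\sqrt{s_0}$, because $0\le e(\tau)-e(0)\le2\sqrt\tau$. Iteration gives $D_\phi(s)\le Cs^{3/2}$ for all $s=\rho^is_0\ge t_l^{2/3}$. For these $s$, \eqref{eq:basic} and \eqref{eq:conc} show that w.o.p.
\[
 \Delta_X(s)\le D_{e_X}(s)\le Cs^{3/2}.
\]
Since $\Gamma_2(\xi(s))=1/s$, at most $n(\Delta_X(s)+s^{3/2})^2/s\le Cns^2$ eigenvalues lie within $s^{3/2}$ of the largest one. This proves the claim for $\omega=s^{3/2}$. The remaining values of $\omega$ follow by monotonicity.
\end{proof}

\subsection{Comparison with a Gaussian step}\label{sec:key}

\begin{prop}\label{prop:key}
W.o.p.\ the following holds for all $1\le l\le k+1$, all $i$, and all $S\in\HH$ with $\|S\|\le t_l$. If $y_i=\lambda_i(A_{l-1}+S+W_l)$, then
\[
 |\lambda_i(A_l+S)-y_i|\le Ct_l^{19/18}\big(t_l+|e_{A_{l-1}+S}(t_l)-y_i|\big).
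\]
\end{prop}

\begin{proof}
We drop the index $l$, write $\eta=t^{1/3}$, and condition on $\FF_{l-1}$. We may assume that $\|\bar A\|\le C$, that $|\lambda_1(\bar A)-\bar\lambda|\le t$, and that the bound of Lemma~\ref{lem:count} holds. Put $D=\lambda_1(\bar A)+t-\bar A$. That bound gives $\tr D^{-1}\le C$, so $0\le e_{\bar A}(t)-\lambda_1(\bar A)\le Ct$. It therefore suffices to prove the claim with $\bar\lambda$ in place of $e_{A_{l-1}+S}(t)$.

\emph{Quadratic forms.} Let $\omega_j=2^jt$, let $P_j$ be the spectral projection of $D$ on $[\omega_j,2\omega_j)$, and let $\Pi_j=P_0+\dots+P_j$. Only indices with $\omega_j\le C$ occur, and $\rank\Pi_j\le Cn\omega_j^{4/3}$. Consider the pairs
\[
 (Y,\ell)=(W,t^{1/2}),\quad(R,t^{3/2}),\quad(Z,t^2/\eta),\qquad\text{where } Z=R\GG W+W\GG R-\EE .
\]
For each pair, w.o.p.\ $\|\Pi_jY\Pi_j\|\le C\ell\omega_j^{2/3}$ for all $j$. For $W$ and $R$ this is \eqref{eq:net}. For $Z$, first truncate the eigenvalues of $W$ at $\pm Ct^{1/2}$ and those of $R$ at $\pm Ct^{3/2}$. The truncation has no effect outside an event of probability $Ce^{-n}$, and it changes the mean of $Z$ by an exponentially small amount. The truncated $Z$ is $Ct^2/\eta$-Lipschitz, so \eqref{eq:net} applies to it.

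For any vector $x$ we have $x^*Yx=\sum_j\big((P_jx)^*Y\Pi_jx+(\Pi_{j-1}x)^*YP_jx\big)$. Hence, for $|x|\le1$,
\begin{equation}\label{eq:form}
 |x^*Yx|\le C\ell\sum_j\omega_j^{2/3}|P_jx|\le C\ell\,(x^*Dx)^{1/2}.
\end{equation}
In particular, $\|R\|\le Ct^{3/2}$.

\emph{Eigenvectors.} For $0\le\sigma\le1$ put $H_\sigma=\bar A+S+W+\sigma R+(1-\sigma)\EE$. Then $H_0=A_{l-1}+S+W$ and $H_1=A_l+S$. Let $x$ be a unit eigenvector of $H_\sigma$ with eigenvalue $\lambda$, and put $\kappa=t+|\bar\lambda-\lambda|$. The eigenvalue equation gives
\begin{equation}\label{eq:ev}
 (\bar\lambda-\bar A)x=Wx+O(\kappa)
\end{equation}
in the Euclidean norm. With \eqref{eq:form}, this yields $x^*Dx\le C\kappa+C(t\,x^*Dx)^{1/2}$. Hence $x^*Dx\le C\kappa$.

Split $x=x'+x''$, where
\[
 x'=\frac{\eta^2}{(\bar\lambda-\bar A)^2+\eta^2}\,x,\qquad x''=\GG(\bar\lambda-\bar A)x .
\]
We have $|P_jx'|\le C\min(1,\eta^2/\omega_j^2)|P_jx|$. The first inequality in \eqref{eq:form} then gives
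\[
 |x'^*Rx'|\le Ct^{3/2}\eta^{1/6}\kappa^{1/2}.
\]
Also $|x''|^2\le Cx^*Dx/\eta\le C\kappa/\eta$, and $x''=\GG Wx+O(\kappa/\eta)$ by \eqref{eq:ev}. Insert these bounds into the identity
\[
 x^*Rx=x'^*Rx'+2\re x^*Rx''-x''^*Rx''.
\]
We find
\[
 x^*(R-\EE)x=x^*Zx+O\big(t^{3/2}\eta^{1/6}\kappa^{1/2}+t^{3/2}\kappa/\eta\big).
\]
By \eqref{eq:form}, $|x^*Zx|\le Ct^2\kappa^{1/2}/\eta$. Since $\kappa^{1/2}\le\kappa t^{-1/2}$ and $\eta=t^{1/3}$, we conclude that
\[
 |x^*(R-\EE)x|\le Ct^{19/18}\kappa .
\]
The function $\sigma\mapsto\lambda_i(H_\sigma)$ is piecewise analytic. Its derivative is $x^*(R-\EE)x$ for a suitable unit eigenvector $x$. Gronwall's inequality completes the proof.
\end{proof}

\subsection{The square root edge on the real axis}\label{sec:real}

Set
\[
 \alpha=0.01,\qquad\delta=0.001,\qquad\theta_l=t_l^{1+\delta},\qquad\epsilon_l=t_l^{\alpha/2}.
\]
For $l\le k$ we have $n^{-0.999}\theta_l^{-3}\le n^{-0.008}\le\epsilon_l$.

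Let $0\le j<k$, and let $S$ be an $\FF_j$-measurable matrix with $\|S\|\le t_k$. Let $\mu_l$ be the spectral measure of $A_l+S$. For $j<l\le k$, let $\nu_l=\mu_{l-1}\boxplus\semi_{t_l}$, and let $E_l=e_{\mu_{l-1}}(t_l)$ be its right endpoint. Write $x_i=\lambda_i(A_l+S)$ and $y_i=\lambda_i(A_{l-1}+S+W_l)$. If $t_0$ is small, then Propositions~\ref{prop:gauss} and~\ref{prop:key} and the inequality \eqref{eq:conc} show that w.o.p., for all $j<l\le k$,
\begin{equation}\label{eq:chain}
 y_1\le E_l+t_l^{2+\alpha},\qquad d_K\Big(\frac1n\sum_i\delta_{y_i},\nu_l\Big)\le n^{-0.999},\qquad
 |x_i-y_i|\le t_l^{1+\alpha}\big(t_l+|E_l-y_i|\big).
\end{equation}
Here $d_K$ is the Kolmogorov distance. These bounds imply $x_1\le E_l+3t_l^{2+\alpha}$.

\begin{lemma}\label{lem:real}
For each $Q\ge1$ there is $t(Q)>0$ with the following property. Suppose that \eqref{eq:chain} holds, that $t_j\le t(Q)$, and that for some $\bar\tau\in[\frac12,1]$ we have $\Delta_{\mu_j}(\tau)\ge\tau^2/Q$ on $[t_{j+1},\bar\tau]$. Then for large $n$, for $j<l\le k$ and for $\theta_l\le\tau\le\bar\tau/2$,
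\[
 \tfrac12t_{j+1}^{3/2}-o(1)\le q_{\mu_l}(\tau)\le3Q,\qquad\Delta_{\mu_l}(\tau)\ge\frac{\tau^2}{20Q}.
\]
\end{lemma}

\begin{proof}
Constants in this proof depend only on $Q$. By \eqref{eq:basic}, $t_{j+1}^{3/2}\le q_{\mu_j}\le Q$ on $[t_{j+1},\bar\tau]$. Put $\bar\tau_j=\bar\tau$, and suppose inductively that $q_{\mu_{l-1}}\le3Q$ on $[t_l,\bar\tau_{l-1}]$.

Take $w>E_l$ such that $\tau:=\tau_{\nu_l}(w)$ lies in $[\theta_l/2,\bar\tau_{l-1}-t_l]$. By \eqref{eq:basic} and \eqref{eq:semigroup},
\begin{equation}\label{eq:gap}
 w-E_l=\int_0^\tau\frac{s\,ds}{2q_{\mu_{l-1}}(s+t_l)}\ge\frac{\tau^2}{12Q}\ge ct_l^{2+2\delta}.
\end{equation}
Thus $w$ lies to the right of all $x_i$ and $y_i$, and $|x_i-y_i|\le C\epsilon_l(w-y_i)$. Integrating by parts and using the bound on $d_K$, we get
\[
 \Gamma_p^{\mu_l}(w)=(1+O(\epsilon_l))\,\Gamma_p^{\nu_l}(w)+O(n^{-0.999}\tau^{-2p}),\qquad p=2,3 .
\]
Consequently,
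\begin{equation}\label{eq:step}
 \tau_{\mu_l}(w)=(1+O(\epsilon_l))\,\tau,\qquad
 q_{\mu_l}\big(\tau_{\mu_l}(w)\big)=(1+O(\epsilon_l))\,q_{\mu_{l-1}}(\tau+t_l)+O(n^{-0.008}).
\end{equation}
As $w$ varies, $\tau_{\mu_l}(w)$ covers $[\theta_l,\bar\tau_l]$, where $\bar\tau_l=(1-C\epsilon_l)(\bar\tau_{l-1}-t_l)$. If $t(Q)$ is small, then $\theta_l\le t_l/2$ and $\sum_{l>j}\epsilon_l$ is as small as we wish. Since there are $O(\log n)$ steps, the induction closes with $\bar\tau_l\ge\bar\tau/2$ and with the stated bounds on $q$. The bound on $\Delta$ follows from \eqref{eq:gap}, \eqref{eq:step} and $x_1\le E_l+3t_l^{2+\alpha}$.
\end{proof}

We now fix the parameters. Let $c\le1$ be the constant of Proposition~\ref{prop:macro} for $A_0^\circ$. By Lemma~\ref{lem:A}(d), it does not depend on $t_0$. Put $Q=16/c^2$. Choose $t_0\le t(Q)$ small enough for all the preceding statements, and put $x_0=t_1^2/Q$. Then choose $a_*$ so that $\|A_0-A_0^\circ\|\le x_0/4$.

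With these choices, w.o.p.\ $\Gamma_2^{A_0}(\lambda_1(A_0)+x)\ge(Qx)^{-1/2}$ on $[x_0,1]$. This implies $\Delta_{A_0}(\tau)\ge\tau^2/Q$ on $[t_1,1]$. From now on, constants may depend on $t_0$. Apply Lemma~\ref{lem:real} with $j=0$ and $S=0$, and use \eqref{eq:gap}. We find that w.o.p., for $1\le l\le k$ and $\theta_l\le\tau\le1/2$,
\begin{equation}\label{eq:regular}
 q_{A_l}(\tau)\asymp1,\qquad\Delta_{A_l}(\tau)\ge\frac{\tau^2}{20Q},\qquad\xi_{A_l}(\tau)-E_l\asymp\tau^2 .
\end{equation}
The last relation can be restated as
\begin{equation}\label{eq:regular2}
 \Gamma_2^{A_l}(E_l+x)\asymp x^{-1/2},\qquad C\theta_l^2\le x\le c .
\end{equation}

\subsection{The square root edge in the complex plane}\label{sec:complex}

Let $S=0$ and $\eta_*=n^{-0.6603}$. Note that $t_k^{2+\alpha}\ll\theta_k^2\ll\eta_*\ll t_k^2$, with each ratio a power of $n$.

\begin{lemma}\label{lem:complex}
There is $\kappa_0>0$ such that for large $n$, whenever \eqref{eq:chain} and \eqref{eq:regular} hold, the matrix $A_k$ satisfies \eqref{eq:LY} with $E=E_k$.
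\end{lemma}

\begin{proof}
Write $g_l=g_{\mu_l}$ and $w=E_k-\kappa+i\eta$. If $\eta\ge\max(\kappa,\eta_*)$, then $|w-x|\asymp E_k+|w-E_k|-x$ on the support of $\mu_k$. In this case the claim follows from \eqref{eq:regular2}, since $|\im g_k(w)|=\eta\,\Gamma_2^{\mu_k}(w)$. It remains to prove that $|\im g_k(w)|\asymp\sqrt\kappa$ when
\begin{equation}\label{eq:range}
 \eta_*\le\kappa\le\kappa_0,\qquad\theta_k\sqrt\kappa\le\eta\le\kappa .
\end{equation}
We follow a discrete characteristic back to a level at which a Taylor expansion is available.

\emph{One step.} For $\im z>0$ or real $z>E_l$, put $z'=z-t_lg_{\nu_l}(z)$. By \eqref{eq:subord}, $g_{l-1}(z')=g_{\nu_l}(z)$. Let $\rho$ be the distance from $z$ to $(-\infty,E_l]$, and let $d=t_l+|z-E_l|$. We claim that if $\rho\ge10t_l^{1+\alpha}d$, then
\begin{equation}\label{eq:onestep}
 |g_l(z)-g_{l-1}(z')|\le Ct_l^{1+\alpha}\big(1+d\,\Gamma_2^{\mu_l}(z)\big)+Cn^{-0.999}/\rho .
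\end{equation}
The last term accounts for the Kolmogorov distance in \eqref{eq:chain}. Since $|x_i-y_i|\le|z-y_i|/2$, replacing $y_i$ by $x_i$ costs at most
\[
 Ct_l^{1+\alpha}\int\frac{t_l+|E_l-x|}{|z-x|^2}\,d\mu_l(x).
\]
The region $|E_l-x|\le2d$ contributes at most $3d\,\Gamma_2^{\mu_l}(z)$ to the integral. The remaining region contributes at most $C\int_{x<E_l-t_l}(E_l-x)^{-1}d\mu_l$, which is bounded by \eqref{eq:regular2}. This proves \eqref{eq:onestep}.

\emph{Two trajectories.} Put $w_k=w$ and $v_k=\xi_{\mu_k}(\theta_k)$. Define $w_{l-1}=w_l'$ and $v_{l-1}=v_l'$, and set
\[
 \zeta_l=w_l-v_l,\qquad\pi_l=g_l(w_l)-g_l(v_l),\qquad\tau_l=\tau_{\mu_l}(v_l).
\]
Then $\zeta_{l-1}=\zeta_l-t_l\pi_{l-1}$. Consider the statement
\[
 \mathcal P(K):\qquad|\pi_k|\le K\sqrt\kappa\quad\text{and}\quad|\im\pi_k|\ge\sqrt\kappa/K .
\]
For large $K$ it holds at $\eta=\kappa$. Indeed, the lower bound was proved above. The upper bound follows by integrating $|g_k'|\le\Gamma_2^{\mu_k}$ from $v_k$ to $w$, first along the real axis and then along a circle centered at $E_k$. By continuity in $\eta$, it suffices to show that $\mathcal P(2K)$ implies $\mathcal P(K)$ in the range \eqref{eq:range}.

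Assume $\mathcal P(2K)$. Let $\Lambda$ be a large constant, and let $j$ be the largest index below $k$ with $t_j\ge\Lambda\sqrt\kappa$. Up to \eqref{eq:sum}, constants may depend on $K$ and $\Lambda$. We write $o(1)$ for quantities that tend to zero as $\kappa_0\to0$ and $n\to\infty$. Thus $t_j=o(1)$, and $\theta_l\le C\sqrt\kappa$ for $l\ge j$.

By \eqref{eq:step} and \eqref{eq:semigroup}, $\tau_{l-1}=(1+O(\epsilon_l))\tau_l+t_l$. Hence $t_l/3\le\tau_l\le2t_l$ for $j\le l<k$, and
\begin{equation}\label{eq:tauj}
 \tau_j=\theta_k+\sum_{l=j+1}^kt_l+O(\epsilon_jt_j).
\end{equation}
At $z=v_l$ we have $\rho\ge c\theta_l^2$, $d\le2t_l$ and $\Gamma_2\le1/\theta_l$. So \eqref{eq:onestep} applies, and its right side is $O(\epsilon_l\theta_l)=O(\epsilon_l\sqrt\kappa)$.

Next let $l>j$, and suppose that $|\pi_i-\pi_k|\le\sqrt\kappa/(4K)$ for all $i\ge l$. We have $\im w_l\ge c\theta_l\sqrt\kappa$. This holds by \eqref{eq:range} if $l=k$, and because $\im w_l\ge t_{l+1}|\im\pi_l|$ if $l<k$. Therefore, at $z=w_l$,
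\[
 \rho\ge c\theta_l\sqrt\kappa,\qquad\Gamma_2=\frac{|\im\pi_l|}{\im w_l}\le\frac C{\theta_l},\qquad d\le C(t_l+\kappa)\le Ct_l^{-\delta}\sqrt\kappa .
\]
Again \eqref{eq:onestep} applies, and its right side is $O(\epsilon_l\sqrt\kappa)$. By downward induction, $|\pi_l-\pi_k|\le C\epsilon_j\sqrt\kappa$ for all $l\ge j$. Summing the recursion for $\zeta_l$ and using \eqref{eq:tauj}, we obtain
\begin{equation}\label{eq:sum}
 \zeta_j+\tau_j\pi_j=\zeta_k+\theta_k\pi_j+O(\epsilon_jt_j\sqrt\kappa)=-\kappa+i\eta+o(\kappa).
\end{equation}
Here we used $\theta_k^2=o(\kappa)$ and $\epsilon_jt_j=o(\theta_j)$.

\emph{Taylor expansion.} In this step the constants do not depend on $K$ or $\Lambda$. We have
\[
 |\zeta_j|\le2\kappa+3Kt_j\sqrt\kappa\le5Kt_j^2/\Lambda ,
\]
while $v_j$ is at distance at least $ct_j^2$ from the support of $\mu_j$. With $q=q_{\mu_j}(\tau_j)\asymp1$, it follows that
\[
 \pi_j=-\frac{\zeta_j}{\tau_j}+\frac{q\,\zeta_j^2}{\tau_j^3}\big(1+O(K/\Lambda)\big).
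\]
Hence $\zeta_j+\tau_j\pi_j=q\pi_j^2(1+O(K/\Lambda))$. Compare this with \eqref{eq:sum}. Choosing first $\Lambda$ large and then $\kappa_0$ small, we get $|q\pi_k^2+\kappa-i\eta|\le\kappa/2$. Thus $|\pi_k|^2\le2\kappa/q$ and $(\im\pi_k)^2\ge\kappa/(2q)$. The bounds on $q$ do not depend on $K$, so this is $\mathcal P(K)$ if $K$ was chosen large enough.
\end{proof}

\section{When $t\asymp n^{-0.33}$}\label{sec:micro}

\subsection{Concentration of the edge}

The Poincar\'e inequality alone does not locate $e_{A_k}(t_k)$ with precision $n^{-2/3}$. We need to know that its gradient cannot be predicted at earlier times. This is an instance of the relation between chaos and superconcentration found by Chatterjee \cite{Cha}.

\begin{lemma}\label{lem:var}
Uniformly for $t_k/2\le\tau\le2t_k$, we have $\Var e_{A_k}(\tau)=O(n^{-4/3-1/300})$.
\end{lemma}

\begin{proof}
The gradient of $A\mapsto e_A(\tau)$ at $A_k$ is
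\[
 X=\frac\tau n\big(\xi_{A_k}(\tau)-A_k\big)^{-2}.
\]
This is a positive matrix of trace one. We first show that
\begin{equation}\label{eq:chaos}
 \E\big|\E[X\mid\FF(s)]\big|^2\le\frac C{nt_k}\Big(n^{1/3}+\frac1{(T-s)^2}\Big),\qquad0\le s\le u_k .
\end{equation}
The left side increases in $s$ and is at most $\E\|\E[X\mid\FF(s)]\|$. Hence it suffices to prove
\[
 \E\|\E[X\mid\FF_j]\|\le\frac C{nt_kt_j^2}\qquad\text{whenever }t_j\le n^{-1/6}.
\]
For $j=k$ this follows from \eqref{eq:regular}.

Let $j<k$, and let $v$ be an $\FF_j$-measurable unit top eigenvector of $\E[X\mid\FF_j]$. Consider the spike $S=t_j^2vv^*/(160Q)$. It has norm at most $t_k$. Adding $S$ increases $\xi$, and it raises the largest eigenvalue by at most $\|S\|$. So \eqref{eq:regular} gives $\Delta_{A_j+S}(\tau')\ge\tau'^2/(40Q)$ on $[t_{j+1},\frac12]$. By Lemma~\ref{lem:real}, w.o.p.\ the point $w=\xi_{A_k+S}(\tau/2)$ satisfies
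\[
 w\ge\lambda_1(A_k+S)+ct_k^2 .
\]
By interlacing, $\Gamma_2^{A_k}(w)\ge2/\tau-C/(nt_k^4)\ge1/\tau$. Thus $\xi:=\xi_{A_k}(\tau)\ge w$. Using the convexity of $e$, and then interlacing once more, we have w.o.p.
\[
 \Tr XS\le e_{A_k+S}(\tau)-e_{A_k}(\tau)\le\tau\big(g_{A_k+S}(\xi)-g_{A_k}(\xi)\big)\le\frac C{nt_k}.
\]
Since $\E\|\E[X\mid\FF_j]\|=\E\,v^*Xv$, this proves \eqref{eq:chaos}.

Write $u=u_k$ and $e_{A_k}(\tau)=\phi(M_u)$. By Lemma~\ref{lem:A}(a), $|\nabla\phi(M_u)-(X,0,\dots,0)|\le Ct_k$. Let $y(s)$ be the $L^2$ norm of $\E[\nabla\phi(M_u)\mid\FF(s)]$. Then \eqref{eq:chaos} gives
\[
 y(0)^2+\int_0^uy(s)^2ds\le C\Big(\frac1{n^{2/3}t_k}+\frac1{nt_k^2}+t_k^2\Big)\le Cn^{-1/3-1/300}.
\]
Let $J_s$ be the derivative of $M_u$ with respect to $M_s$. Let $Z_s=\E[J_s^*\nabla\phi(M_u)\mid\FF(s)]$, and let $z(s)$ be its $L^2$ norm. The backward equation $J_s=I+\int_s^uJ_r\,Db(r,M_r)\,dr$ gives
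\[
 Z_s=\E[\nabla\phi(M_u)\mid\FF(s)]+\int_s^u\E[Db(r,M_r)^*Z_r\mid\FF(s)]\,dr .
\]
Hence $z(s)\le y(s)+L\int_s^uz$, and so $z(s)\le y(s)+C(\int_0^uy^2)^{1/2}$. Apply the Clark--Ocone formula to $B$, and the Gaussian Poincar\'e inequality to $M_0$. This yields
\[
 \Var\phi(M_u)\le\frac Cn\Big(z(0)^2+\int_0^uz(s)^2ds\Big)\le Cn^{-4/3-1/300}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Write $t=t_k$, $e=e_{A_k}$ and $q=q_{A_k}$. By Lemma~\ref{lem:var}, $e(t)-\E e(t)=o(n^{-2/3})$ in probability. We take $\mathbf e_n^1=\E e(t)$.

For the scaling factor, note that $(\log q)'=3/\tau-3\tau\Gamma_4/(2q\Gamma_3)$ and $\Gamma_4/\Gamma_3\le1/\Delta$, where $\Gamma_3$ and $\Gamma_4$ are evaluated at $\xi(\tau)$. So \eqref{eq:regular} gives $q'=O(1/t)$ on $[t/2,2t]$. With $h=n^{-1/3}$, it follows that w.o.p.
\[
 \frac1{2q(t)}=\frac{2e(t)-e(t+h)-e(t-h)}{h^2}+O(h/t).
\]
By Lemma~\ref{lem:var}, the right side differs from a deterministic number by $o(1)$ in probability. Since $q(t)\asymp1$ w.o.p., there is a deterministic $\gamma_n^1\asymp1$ such that $q(t)^{-1/3}-\gamma_n^1\to0$ in probability.

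Let $y_j=\lambda_j(A_k+W_{k+1})$. By Lemma~\ref{lem:complex} and Proposition~\ref{prop:LY}, the conditional law of
\[
 \big(\gamma_n^1n^{2/3}(y_j-\mathbf e_n^1)\big)_{j\le r}
\]
given $\FF_k$ converges in probability to $\mathrm{TW}_{\beta,r}$. Proposition~\ref{prop:key}, with $l=k+1$ and $S=0$, shows that with probability tending to one
\[
 \max_{j\le r}|\lambda_j(M_T^1)-y_j|\le Ct^{37/18}=o(n^{-2/3}).
\]
The same construction, with the same $t_0$, applies to each component. The increments $B_T^i-B^i_{u_k}$ are independent of each other and of $\FF_k$. Hence the $m$ limits are independent.\qed

\subsection{Proof of Theorems~\ref{thm:poly} and~\ref{thm:stat}}

For Theorem~\ref{thm:poly}, assume that $\|\A\|\le1$. With probability tending to one, $\|M_0\|$ and $\sup_{t\le T}\|B_t\|$ are bounded by a constant. The process $Y=M-B$ is $C^1$ in time. Put $y=\|Y\|$, and evaluate $\dot Y^i$ on an eigenvector of $Y^i$ with eigenvalue $\pm y$. This gives, for the right derivative,
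\[
 y'\le-cy^{2d-1}+C(1+y)^{2d-2}.
\]
Thus the solution does not explode, and on the above event $\sup_{t\le T}\|M_t\|\le K$ for a constant $K$. Let $\chi$ be a smooth compactly supported function that equals the identity on $[-K-1,K+1]$. By Fourier inversion, $X\mapsto\chi(X)$ is Lipschitz for both norms. Hence Theorem~\ref{thm:main} applies to the drift $b(\chi(M^1),\dots,\chi(M^m))$. The two solutions agree with probability tending to one. This proves Theorem~\ref{thm:poly}.

For Theorem~\ref{thm:stat} it suffices to check \eqref{eq:a3}, with a larger $L$, for the stationary law. By contractivity, a stationary $M_0$ is the limit of the solutions started from zero at times tending to $-\infty$. It is an equivariant function of the increments of $B$ on $(-\infty,0]$. It\^o's formula gives $\E|M_0|^2\le Cn$, and so $\|\E M_0\|\le C$ by symmetry.

Add $h$ to $B$, call the new solution $\tilde M$, and put $y(s)=\int_{-\infty}^se^{r-s}\dot h(r)\,dr$. The difference $D=\tilde M-M-y$ satisfies $|D|'\le-|D|/L+(L+1)|y|$. Therefore
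\[
 |\tilde M_0-M_0|\le|y(0)|+C\Big(\int_{-\infty}^0e^{s/L}|y(s)|^2ds\Big)^{1/2}.
\]
On scalar functions, the map $\dot h\mapsto(y(0),e^{s/2L}y)$ is Hilbert--Schmidt, hence compact. As in Lemma~\ref{lem:flow}, this shows that $M_0$ is tame.\qed

\section{Summary of results on Gaussian matrices and free convolution}\label{sec:known}

Let $Z$ be an $\ell$-Lipschitz function of the noise. If $Z$ is real-valued, then Gaussian concentration and the Poincar\'e inequality give
\begin{equation}\label{eq:conc}
 \Prob(|Z-\E Z|>x)\le2e^{-nx^2/(4\ell^2)},\qquad\Var Z\le2\ell^2/n .
\end{equation}
Suppose instead that $Z$ is $\HH$-valued and centered, and let $\Pi$ be a deterministic projection. Applying \eqref{eq:conc} to $x^*Zx$, for $x$ in a net of the unit sphere of the range of $\Pi$, gives
\begin{equation}\label{eq:net}
 \Prob\big(\|\Pi Z\Pi\|>C\ell\sqrt{r/n}\big)\le2e^{-r}\quad\text{for all }r\ge\rank\Pi,\qquad\E\|Z\|^4\le C\ell^4 .
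\end{equation}

Let $\mu$ be the spectral measure of a matrix, and let $\nu=\mu\boxplus\semi_t$. By \cite{Bia}, $\nu$ has a density bounded by $t^{-1/2}$, its right endpoint is $e_\mu(t)$, and
\begin{equation}\label{eq:subord}
 g_\nu(z)=g_\mu(z'),\qquad z'=z-tg_\nu(z).
\end{equation}
The map $z\mapsto z'$ sends $(e_\mu(t),\infty)$ onto $(\xi_\mu(t),\infty)$. Differentiating \eqref{eq:subord} on this interval gives
\begin{equation}\label{eq:semigroup}
 \tau_\mu(z')=\tau_\nu(z)+t,\qquad q_\nu(\tau)=q_\mu(\tau+t).
\end{equation}

\begin{prop}\label{prop:gauss}
Let $A\in\HH$ be deterministic. For all $t>0$,
\begin{equation}\label{eq:bcsh}
 0\le e_A(t)-\E\lambda_1(A+B_t^1)\le C\sqrt t\,n^{-1/4}(\log n)^{3/4}.
\end{equation}
If $\|A\|\le C$ and $n^{-1}\le t\le1$, then w.o.p.\ the spectral measure of $A+B^1_t$ is within Kolmogorov distance $n^{-0.999}$ of $\mu\boxplus\semi_t$, where $\mu$ is the spectral measure of $A$.
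\end{prop}

\begin{proof}
The second inequality in \eqref{eq:bcsh} is a case of \cite[Theorem 1.1]{BCSH}. There the comparison is with the upper edge of a free model, which equals $e_A(t)+O(\sqrt{t/n})$ by Lehner's formula.

The first inequality is a standard use of the Sudakov--Fernique inequality (cf.\ \cite{CY}). On the unit sphere, the increments of $x^*B_t^1x$ are dominated by those of $2\sqrt{t/n}\,\re y^*x$, where $y$ is a standard real or complex Gaussian vector. For $w>\lambda_1(A)$ and $|x|=1$,
\[
 x^*Ax+2\sqrt{t/n}\,\re y^*x\le w+\tfrac tn\,y^*(w-A)^{-1}y ,
\]
and the right side has mean $w+tg_A(w)$.

By \cite[Corollary 3.2]{HL} with zero potential, w.o.p.\ each eigenvalue of $A+B_t^1$ lies, up to $n^{-10}$, between quantiles of $\mu\boxplus\semi_t$ whose indices differ from its own by a power of $\log n$. The result is stated there for $t\le(\log n)^{-2}$, and dividing the matrices by $\log n$ extends it to $t\le1$. The last assertion follows from this and the bound on the density.
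\end{proof}

\begin{prop}[Landon and Yau {\cite[Theorem 2.2]{LY}}]\label{prop:LY}
Let $\eta_*=n^{-\phi}$ with $0<\phi\le2/3$, and let $\kappa_0,\varepsilon>0$. Let $A\in\HH$ be deterministic, with $\|A\|\le C$ and $\lambda_1(A)<E+\eta_*$. Suppose that
\begin{equation}\label{eq:LY}
 |\im g_A(E-\kappa+i\eta)|\asymp
 \begin{cases}
 \sqrt{\kappa+\eta},&0\le\kappa\le\kappa_0,\quad\eta_*+\sqrt{\eta_*\kappa}\le\eta\le10\kappa_0,\\
 \eta/\sqrt{|\kappa|+\eta},&-\kappa_0\le\kappa\le0,\quad\eta_*\le\eta\le10\kappa_0 .
 \end{cases}
\end{equation}
If $n^\varepsilon\sqrt{\eta_*}\le t\le n^{-\varepsilon}$, then the law of
\[
 \Big(q_A(t)^{-1/3}n^{2/3}\big(\lambda_j(A+B^1_t)-e_A(t)\big)\Big)_{j\le r}
\]
converges to $\mathrm{TW}_{\beta,r}$, uniformly over such $A$.
\end{prop}

We have reflected and rescaled the statement in \cite{LY}. That paper asserts the result for both symmetry classes and writes out the theorem and its proof for $\beta=1$. For $\beta=2$ we use the Hermitian version.

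\begin{prop}\label{prop:haag}
Fix $p$ and $d$. With probability tending to one, every equivariant polynomial map $P:\HH^p\to\HH$ of degree less than $d$ satisfies, at $G=(G_1,\dots,G_p)$,
\[
 \|P(G)\|\le2d^{3/2}\big(\tr P(G)^2\big)^{1/2}.
\]
\end{prop}

\begin{proof}
By \cite{Pro}, $P$ is a linear combination of words of length less than $d$ in the matrices, multiplied by products of traces. So for each $G$ there is a non-commutative polynomial $f$ of degree less than $d$ with $P(G)=f(G)$.

Let $s$ be a free semicircular family. The Haagerup inequality of Bo\.zejko \cite{Boz} states that $\|h(s)\|\le(j+1)\|h(s)\|_2$ if $h(s)$ lies in the $j$th Wick chaos. Hence $\|f(s)\|\le d^{3/2}\|f(s)\|_2$. For each fixed $f$, the operator norm and the normalized $2$-norm of $f(G)$ converge in probability to those of $f(s)$. See \cite{HT} for $\beta=2$ and \cite{Sch} for $\beta=1$. Pointwise convergence of seminorms on a finite-dimensional space is uniform on its unit sphere, and the claim follows.
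\end{proof}

\begin{thebibliography}{99}
\bibitem{AdH} A.~Adhikari and J.~Huang. Dyson Brownian motion for general $\beta$ and potential at the edge. \emph{Probab. Theory Related Fields} 178, 2020.
\bibitem{AgH} A.~Aggarwal and J.~Huang. Edge rigidity of Dyson Brownian motion with general initial data. arXiv:2308.04236.
\bibitem{BBP} J.~Baik, G.~Ben Arous and S.~P\'ech\'e. Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. \emph{Ann. Probab.} 33, 2005.
\bibitem{BW} J.~Baik and D.~Wang. On the largest eigenvalue of a Hermitian random matrix model with spiked external source I. Rank one case. arXiv:1010.4604.
\bibitem{BCSH} A.~S.~Bandeira, G.~Cipolloni, D.~Schr\"oder and R.~van Handel. Matrix concentration inequalities and free probability II. Two-sided bounds and applications. arXiv:2406.11453.
\bibitem{Bia} P.~Biane. On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.} 46, 1997.
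\bibitem{Bia2} P.~Biane. Free hypercontractivity. \emph{Comm. Math. Phys.} 184, 1997.
\bibitem{BS} P.~Biane and R.~Speicher. Free diffusions, free entropy and free Fisher information. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 37, 2001.
\bibitem{BEY} P.~Bourgade, L.~Erd\H{o}s and H.-T.~Yau. Edge universality of beta ensembles. \emph{Comm. Math. Phys.} 332, 2014.
\bibitem{Boz} M.~Bo\.zejko. Ultracontractivity and strong Sobolev inequality for $q$-Ornstein--Uhlenbeck semigroup ($-1<q<1$). \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 2, 1999.
\bibitem{Cha} S.~Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.
\bibitem{CIK} T.~Claeys, A.~Its and I.~Krasovsky. Higher-order analogues of the Tracy--Widom distribution and the Painlev\'e II hierarchy. \emph{Comm. Pure Appl. Math.} 63, 2010.
\bibitem{CY} B.~Collins and Y.~Yamagishi. A Sudakov--Fernique proof of Lehner-type edge bounds for matrix-valued GUE sums. arXiv:2606.21137.
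\bibitem{FG} A.~Figalli and A.~Guionnet. Universality in several-matrix models via approximate transport maps. \emph{Acta Math.} 217, 2016.
\bibitem{HT} U.~Haagerup and S.~Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. \emph{Ann. of Math.} 162, 2005.
\bibitem{HL} J.~Huang and B.~Landon. Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. \emph{Probab. Theory Related Fields} 175, 2019. arXiv:1612.06306.
\bibitem{HXX} J.~Huang, S.~Xu and Y.~Xu. Dynamical edge universality and the Airy$_\beta$ line ensemble. arXiv:2611.25364.
\bibitem{JNP} D.~Jekel, E.~A.~Nikitopoulos and F.~Parraud. Asymptotic expansion for transport maps between laws of multimatrix models. arXiv:2604.03213.
\bibitem{KM} A.~B.~J.~Kuijlaars and K.~T-R~McLaughlin. Generic behavior of the density of states in random matrix theory and equilibrium problems in the presence of real analytic external fields. \emph{Comm. Pure Appl. Math.} 53, 2000.
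\bibitem{LY} B.~Landon and H.-T.~Yau. Edge statistics of Dyson Brownian motion. arXiv:1712.03881.
\bibitem{Pec} S.~P\'ech\'e. The largest eigenvalue of small rank perturbations of Hermitian random matrices. \emph{Probab. Theory Related Fields} 134, 2006.
\bibitem{Pro} C.~Procesi. The invariant theory of $n\times n$ matrices. \emph{Adv. Math.} 19, 1976.
\bibitem{Sch} H.~Schultz. Non-commutative polynomials of independent Gaussian random matrices. The real and symplectic cases. \emph{Probab. Theory Related Fields} 131, 2005.
\end{thebibliography}

\end{document}
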